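\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Stable nonlocal phase transitions]{Rigidity of stable solutions in nonlocal phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions of
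$$\triangle^{\frac12}u=W'(u)\quad\mbox{in}\quad\R^n,$$
with $W$ a standard double well potential, are one-dimensional when $n\le7$. No minimality, flatness or energy growth is assumed. It follows that De Giorgi's conjecture for the half Laplacian holds up to dimension $8$, with no hypothesis on the limits at infinity.
\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the classification of global solutions of
\be\label{eq}
\triangle^{1/2}u=W'(u),\qquad |u|\le1\quad\mbox{in}\quad\R^n,
\ee
where
$$\triangle^{1/2}u(x)=PV\int_{\R^n}(u(y)-u(x))K(x-y)\,dy,\qquad K(x):=|x|^{-n-1}.$$
The potential $W\in C^{2,\alpha}([-1,1])$ is positive in $(-1,1)$, and
$$W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)>0.$$

Savin \cite[Theorem 1.1]{S2} proved that a global minimizer of the associated energy is one-dimensional if its $0$ level set is asymptotically flat, that is, if
\be\label{flat}
\{u=0\}\cap B_{l_k}\subset\{|x\cdot\xi_k|<\theta_k\},\qquad |\xi_k|=1,\quad l_k\to\infty,\quad \theta_k/l_k\to0.
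\ee
He deduced the classification of minimizers for $n\le7$, and of monotone solutions with limits $\pm1$ for $n\le8$. The other powers of the Laplacian were treated in \cite{S1,DSV}.

In this paper we assume only that $u$ is stable:
$$Q(\varphi):=\frac12\iint(\varphi(x)-\varphi(y))^2K(x-y)\,dxdy+\int W''(u)\varphi^2\,dx\ge0$$
for all Lipschitz $\varphi$ with compact support. To exclude solutions that live in intermediate wells of $W$, we suppose throughout that \emph{at least one} of the following holds:

(H1) $W''<0$ at every critical point of $W$ in $(-1,1)$;

(H2) $\sup|u|=1$.

\noindent The model $W=\frac14(1-u^2)^2$ satisfies (H1), and global minimizers satisfy (H2) for every $W$. Our main result is the following.

\begin{thm}\label{TM}
A stable solution of \eqref{eq} is one-dimensional in dimension $n\le7$.
\end{thm}

Precisely, either $u\equiv\pm1$, or $u$ is a \emph{layer}: a monotone function of one variable $x\cdot e$, with limits $\pm1$. As a consequence we remove the limit assumption from \cite[Theorem 1.3]{S2}.

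\begin{thm}\label{T8}
Assume (H1), and let $u$ solve \eqref{eq} with $\p_nu>0$. If $n\le8$ then $u$ is one-dimensional.
\end{thm}

Along the way we find that, in every dimension, stability can replace minimality in Savin's theorem at the price of a logarithmic rate.

\begin{thm}\label{Tall}
Let $n$ be arbitrary. A stable solution of \eqref{eq} which satisfies \eqref{flat} with $\theta_k\le l_k(\log l_k)^{-9}$ is one-dimensional.
\end{thm}

Theorem \ref{TM} is due to Cabr\'e and Sol\`a-Morales \cite{CS} for $n=2$, and to Figalli and Serra \cite{FS} for $n=3$. Theorem \ref{T8} was known for $n\le4$, see \cite{CS,CC1,FS}. These works allow general nonlinearities. We expect that the dimensions $7$ and $8$ are optimal, but we do not prove it. Stable solutions which are not one-dimensional exist for $n\ge14$, see \cite{FeS}.

For the classical Laplacian the corresponding problem was solved recently, in \cite{CFFFS,L} for stable solutions in $\R^3$ and in \cite{O} up to $\R^7$. We do not use these results. For powers below $1/2$ the problem reduces to the classification of stable nonlocal minimal cones \cite{CCS}. In the nearly local regime such cones were studied by Chan, Dipierro, Serra and Valdinoci \cite{CDSV} in $\R^4$, and by Dipierro, Serra, Tsiamis and Valdinoci \cite{DSTV} in higher dimensions. This reduction is not available for the power $1/2$, where the energy is not scale invariant and the area of the rescaled interfaces is not known to be bounded.

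We use the following results on minimal hypersurfaces.

(M1) \emph{A complete, connected, two-sided stable minimal hypersurface immersed in $\R^n$, $3\le n\le7$, is a hyperplane.} This is classical for $n=3$. It was proved in \cite{CL,CLMS,Ma} for $n=4,5,6$, and by Hong, Li and Wang \cite{HLW} for $n=7$. The recent preprint \cite{HLW} is needed only for the top dimension in Theorems \ref{TM} and \ref{T8}.

(M2) \emph{The universal cover of a limit leaf of a codimension one minimal lamination is stable} \cite{MPR}, and \emph{there is no complete orientable stable minimal hypersurface immersed in $S^k$, $3\le k\le6$} \cite{CMR}.

(M3) \emph{A stable minimal hypercone in $\R^k$, $3\le k\le7$, with smooth closed link is a hyperplane} \cite{Si}.

Here is the idea of the proof. Stability gives an energy bound $R^{n-1}(\log R)^{3/2}$, which improves the exponent $2$ of \cite{FS}. Since $3/2<2$, the monotonicity formula provides a long range of scales on which \emph{every} sheet of $\{u=0\}$ is nearly conical around the set $Z$ of irregular points, although the number of sheets may be unbounded. On this range the sheets turn out to be flat graphs outside a small neighborhood of $Z$. The gap $d$ between two consecutive graphs behaves like a stable supersolution of
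$$(\log R)\,\triangle d=4/d\quad\mbox{in}\quad\R^{n-1},$$
and it cannot close up near $Z$ if $n-1\le6$. We conclude that $Z$ is empty.

Several ingredients have known antecedents. The use of stability for $BV$ bounds comes from \cite{CSV,FS}, and \eqref{SZ} is a nonlocal form of the inequality in \cite{SZ}. The reduction to a system for the sheets was developed for the Laplacian by Wang and Wei \cite{WW}. The system relevant here was found by D\'avila, del Pino and Wei \cite{DDW} for nonlocal minimal surfaces. In that setting, sheet separation and the use of stable Bernstein theorems and of laminations of the sphere appear in \cite{CDSV,DSTV}. Negative powers as test functions for $\triangle d=1/d$ go back to Meadows \cite{Me}. Our choice of a point of least density is in the spirit of \cite{FlS}.

The paper is organized as follows. Section 2 contains the energy estimates. In Section 3 we bound the normal pointwise and prove Theorem \ref{Tall}. In Sections 4 and 5 we estimate the mean curvature of the sheets and their separation. Section 6 deals with blow-down limits, and Theorems \ref{TM} and \ref{T8} are proved in Section 7.

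\section{Energy estimates}

We fix a stable solution $u$. By \cite{CS} it is bounded in $C^{2,\alpha}(\R^n)$ for some $\alpha>0$, so its translates are precompact in $C^2_{loc}$. Adding variables preserves stability and multiplies $W$ by a constant, hence we may assume $n\ge3$. We write
$$m:=n-1,\qquad x=(x',x_n),\qquad w:=|\nabla u|,\qquad \nabla u=w\nu,\quad|\nu|=1,$$
and $B_r'$ denotes a ball in $\R^m$. We choose $c_1,c_2>0$ with $W''(t)\ge c_2$ for $|t|\ge1-c_1$, and define the transition set
$$\T:=\{|u|\le1-c_1\}.$$

Constants $c$, $C$ may depend on $n$, $W$ and $u$, but they do not change under rigid motions of $u$. The radius $R$ is always large, $L:=\log R$ unless stated otherwise, and $o(1)$ refers to $R\to\infty$. We fix a smooth radial cutoff $\chi$, equal to $1$ in $B_{1/2}$ and supported in $B_1$, and let $\chi_s=\chi(\cdot/s)$. In double integrals $v$ stands for $v(x)$, $\bar v$ for $v(y)$, and $K$ for $K(x-y)$.

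Let $\LL:=\triangle^{1/2}-W''(u)$. Then $\LL\p_iu=0$, and $\LL w\ge0$ weakly. For bounded Lipschitz $v$ we have the identity
\be\label{gs}
Q(\varphi v)=\frac12\iint v\bar v(\varphi-\bar\varphi)^2K-\int\varphi^2v\,\LL v,
\ee
the last term being understood weakly. By comparing $Q(\varphi w)$ with $\sum_iQ(\varphi\p_iu)$ we find
\be\label{SZ}
0\le2Q(\varphi w)=\iint\nabla u\cdot\nabla\bar u\,(\varphi-\bar\varphi)^2K-\iint\varphi\bar\varphi\,w\bar w|\nu-\bar\nu|^2K.
\ee
For $D\subset\R^n$ we define $\A(D):=\iint_{D\times D}w\bar w|\nu-\bar\nu|^2K$, and notice that
\be\label{Alow}
\A(D)\ge2\,({\rm diam}\,D)^{-m-2}\Big(\Big(\int_Dw\Big)^2-\Big|\int_D\nabla u\Big|^2\Big).
\ee

\begin{lem}[$BV$ estimate]\label{BV}
$$\int_{B_R}w\le CL^{1/2}R^m,\qquad\A(B_R)\le CL^{3/2}R^{m-2}.$$
\end{lem}

\begin{proof}
Let $N<\infty$ be the supremum of $R^{-m}\int_Dw$ over all cubes $D$ of side $R$. We take $\varphi=\chi_{2R}$ in \eqref{SZ} and integrate by parts in $y$. Since $|u-\bar u|\le C\min\{1,|x-y|\}$,
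$$\Big|\int\nabla\bar u\,(\varphi-\bar\varphi)^2K\,dy\Big|\le
\begin{cases}CLR^{-2}&\mbox{if }|x|\le4R,\\ CR^m|x|^{-n-1}&\mbox{if }|x|>4R.\end{cases}$$
Integrating against $w\,dx$ we get $\A(B_R)\le CNLR^{m-2}$. The same bound holds for cubes of side $R$.

Choose such a cube with $\int_Dw\ge NR^m/2$ and divide it into $k^n$ equal cubes $D_i$. We have $|\int_{D_i}\nabla u|\le C(R/k)^m$. By \eqref{Alow} and the Cauchy--Schwarz inequality,
$$CNLR^{m-2}\ge\sum\A(D_i)\ge R^{m-2}(cN^2k-Ck^3).$$
If $N$ is large we take $k$ comparable to a small multiple of $N$, and obtain $N^2\le CL$.
\end{proof}

Let $U(X)$, $X=(x,x_{n+1})$, be the harmonic extension of $u$ to $\R^{n+1}_+$, so that $\triangle^{1/2}u=c_n\p_{n+1}U$. Half balls in $\R^{n+1}_+$, together with their flat boundary, are denoted by $\mathcal B^+_r$.

\begin{lem}\label{Dir}
For any $N\ge1$,
$$\int_{\mathcal B_R^+}|\nabla U|^2\le CL\int_{B_{2NR}}w+CN^{-2}R^m.$$
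\end{lem}

\begin{proof}
Let $V=\int_{B_{2NR}}w$. The Poisson formula gives
$$|\nabla U(x,t)|\le C\int|u(x+h)-u(x)|\,(|h|+t)^{-n-1}dh,$$
and $\|u(\cdot+h)-u\|^2_{L^2(B_R)}\le CV\min\{|h|,|h|^{3/2}\}$ for $|h|\le NR$. By Minkowski's inequality,
$$\|\nabla U(\cdot,t)\|_{L^2(B_R)}^2\le CV\min\{t^{-1},t^{-1/2}\}+CR^n(NR)^{-2}.$$
We integrate over $t\in(0,R)$.
\end{proof}

Let
$$d\mu:=\frac{c_n}2|\nabla U|^2dX+W(u)\,dx,\qquad\Phi(x,r):=r^{-m}\mu(\mathcal B^+_r(x)).$$
For $\varphi\in C_c^\infty(\R^{n+1})$ and $\varphi_r=\varphi(\cdot/r)$, multiplication of $\triangle U=0$ by $\varphi_rX\cdot\nabla U$ gives
\be\label{poh}
r\frac d{dr}\Big(r^{-m}\!\int\varphi_r\,d\mu\Big)=r^{-m}\Big(\int W(u)\varphi_r\,dx-c_n\int(X\cdot\nabla U)(\nabla\varphi_r\cdot\nabla U)\,dX\Big).
\ee
In particular we have the monotonicity formula of \cite{CC2},
\be\label{mon}
\Phi(0,R)-\Phi(0,r)=c_n\int_{\mathcal B_R^+\setminus\mathcal B^+_r}\frac{(X\cdot\nabla U)^2}{|X|^{m+2}}\,dX+\int_r^Rs^{-n}\int_{B_s}W(u)\,dx\,ds.
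\ee

The kernel $\mathcal G$ of $(c_2-\triangle^{1/2})^{-1}$ is positive, integrable and bounded by $CK$. If $v\ge0$ is bounded and $\LL v\ge0$, then $(c_2-\triangle^{1/2})v\le Cv\one_\T$, and therefore
\be\label{res}
v\le C\,\mathcal G*(v\one_\T).
\ee

\begin{lem}\label{den}
a) With $s=1+\dist(x,\T)$, we have $w(x)\le Cs^{-3/2}$ and $1-|u(x)|\le Cs^{-1}$.

b) $\int_{B_R}W(u)\le CL^{1/2}R^m$ and $\Phi(x,R)\le CL^{3/2}$.

c) If $x\in\T$ then $\int_{B_R(x)}w\ge cL^{-1}R^m$.
\end{lem}

\begin{proof}
First we claim that no constant in $(-1,1)$ is a limit of translates of $u$. Under (H1) such a constant would be an unstable solution. Assume (H2), and let $a(r)=r^{-n}\int W(u)\varphi_r\,dx$, where $\int\varphi\,dx=1$. By \eqref{poh} and the previous lemmas, $|a'(r)|\le Cr^{-2}(\log r)^{3/2}$. Thus $a(r)$ converges as $r\to\infty$, uniformly with respect to the center, to a limit that does not depend on the center. Hence $W$ takes the same value at all constant limits of translates. By the strong maximum principle $1$ or $-1$ is such a limit, and the claim follows.

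By compactness, $\int_{B_C(x)}w\ge c$ for $x\in\T$. So $|\T\cap B_R|\le C\int_{B_{2R}}w$, and the bound for $w$ follows from \eqref{res} and Lemma \ref{BV}. If $B_s(x)\cap\T=\emptyset$ and, say, $u(x)>0$, then $(c_2-\triangle^{1/2})(1-u)\le C\one_{\R^n\setminus B_s(x)}$. This completes a).

Outside $\T$ we have $W(u)\le CW'(u)^2=C|\triangle^{1/2}u|^2$. We apply Plancherel's identity to $\chi_{4R}u$, and use $|\triangle^{1/2}((1-\chi_{4R})u)|\le C/R$ in $B_R$. We obtain
$$\int_{B_R}W(u)\le C\int_{B_{4R}}w+CR^{m-1},$$
and b) follows. Finally, for $x\in\T$ and $N\ge2$,
$$c\le\Phi(x,1)\le\Phi(x,R)\le CLR^{-m}\int_{B_{2NR}(x)}w+CN^{-2}+CR^{-1}.$$
We get c) by fixing $N$ large.
\end{proof}

\section{Estimates for the normal}

The next lemma says that if, near each point of $\T$, a small fraction of the normals lies in a given cone, then all of them do.

\begin{lem}[Cone lemma]\label{cone}
Let $|e|=1$, $\lambda\in[0,1)$ and $t=RL^{-6}$. Assume that
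\be\label{conehyp}
\int_{B_t(x)}(\p_eu-\lambda w)^+\ge L^{-4}t^m\qquad\mbox{for all }x\in\T\cap B_R.
\ee
If $R\ge C$ then $\p_eu\ge\lambda w-R^{-1}$ in $B_{R/3}$. If moreover $\lambda\ge1/2$, then
$$w\ge c_0,\qquad\nu\cdot e\ge\lambda-CR^{-1}\qquad\mbox{on}\quad\T\cap B_{R/4}.$$
The constants $C$ and $c_0>0$ do not depend on $\lambda$.
\end{lem}

\begin{proof}
Let $\beta=L^6R^{-2}$ and $b=\lambda w-\p_eu-\beta$. Then $\LL b\ge\beta W''(u)$. We apply \eqref{gs} to $b^+=b+b^-$ and obtain
$$\int\varphi^2b^+V\le\frac12\iint b^+\bar b^+(\varphi-\bar\varphi)^2K,\qquad V:=\beta W''(u)+K*b^-.$$
Outside $\T$ we have $V\ge c_2\beta$. On $\T\cap B_R$, \eqref{conehyp} gives $V\ge-C\beta+L^8R^{-2}\ge\beta$.

We choose $\varphi=(\varphi_0-e^{-L^2})^+$ with $\varphi_0=e^{-L^2|x|/R}$. By symmetry we may restrict the double integral to $|x|\le|y|$. There the integrand vanishes unless $x\in B_R$, and $|\varphi-\bar\varphi|\le\varphi_0(x)\min\{1,L^2|x-y|/R\}$. Using $\bar b^+\le2\bar w$ and Lemma \ref{BV} on dyadic annuli around $x$, we find
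$$c\beta\int\varphi^2b^+\le CL^{11/2}R^{-2}\int_{B_R}\varphi_0^2\,b^+\le o(\beta)\Big(\int\varphi^2b^++e^{-2L^2}R^n\Big).$$
Hence $\int_{B_{R/2}}b^+\le Ce^{-L^2}R^n$. Since $b$ is Lipschitz, $b\le\beta$ in $B_{R/3}$. This is the first statement.

For the second it suffices to bound $w$ from below. If this failed, a limit of translates centered at points of $\T$ would satisfy $\p_eu\ge w/2$ in $\R^n$ and $\p_eu(0)=0$. By the strong maximum principle it would be constant, which was excluded in the proof of Lemma \ref{den}.
\end{proof}

We say that $x\in\T$ is \emph{$s$-flat} if, for some unit vector $e$,
$$w\ge c_0,\qquad|\nu-e|\le2/\log s\qquad\mbox{on}\quad\T\cap B_s(x).$$
In this case each line parallel to $e$ meets $\T\cap B_s(x)$ in at most one interval, of bounded length. By continuation, $\{u=0\}\cap B_s(x)$ is a single graph of small slope which crosses the ball.

\begin{cor}\label{count}
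a) If $C\le s\le R$, any $s$-separated set of points of $\T\cap B_R$ which are not $s$-flat has at most $L^C(R/s)^{m-2}$ elements.

b) If $x\in\T$ then $B_R(x)$ contains an $(RL^{-C})$-flat point, and $\Phi(x,R)\ge cL$.
\end{cor}

\begin{proof}
We claim that $0\in\T$ is $(R/4)$-flat if $\A(B_{2R})\le L^{-6m-6}R^{m-2}$. Indeed, by Lemma \ref{den} c) there is $e=\nu(y)$ with $\int_{B_{2R}}w|\nu-e|^2\le CL^{-6m-5}R^m$. For $\lambda=1-L^{-2}$ we have
$$\p_eu-\lambda w=L^{-2}w-\tfrac12w|\nu-e|^2.$$
The left side of \eqref{conehyp} is then at least $(cL^{-3}-CL^{-5})t^m$, and Lemma \ref{cone} gives the claim. Part a) follows by applying the claim at scale $4s$ and summing, in view of Lemma \ref{BV}.

If $B_R(x)$ has no $s$-flat points, then a), Lemma \ref{BV} and Lemma \ref{den} give
$$cL^{-1}R^m\le\int_{B_{R/2}(x)}w\le L^CR^{m-2}s^2+CR^ns^{-3/2}.$$
This is false when $R/s$ is a large power of $L$. At the resulting $s$-flat point $x_1$ we have $\int_{B_r(x_1)}W(u)\ge cr^m$ for $C\le r\le s$. By \eqref{mon}, $\Phi(x,2R)\ge c\,\Phi(x_1,R)\ge cL$.
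\end{proof}

\begin{proof}[Proof of Theorem \ref{Tall}]
If $\T=\emptyset$ then $u$ is constant by \eqref{res}. Otherwise let $R=l_k/4$ and $t=RL^{-6}$, and let $\eps_\pm$ be the signs of $u$ in $B_{l_k}\cap\{\pm x\cdot\xi_k>\theta_k\}$. By Corollary \ref{count} b), $\T$ lies within bounded distance of $\{u=0\}$. The divergence theorem and Lemma \ref{den} a) give
$$\int_{B_t(x)}\nabla u=(\eps_+-\eps_-)|B_t'|\,\xi_k+O(L^{-3}t^m),\qquad x\in\T\cap B_R.$$

Suppose $\eps_+=\eps_-$. Then $\A(B_t(x))\ge cL^{-2}t^{m-2}$ by \eqref{Alow} and Lemma \ref{den} c). By Lemmas \ref{BV} and \ref{den} there are at least $cL^{-3/2}(R/t)^m$ disjoint such balls. So $\A(B_{2R})\ge L^8R^{m-2}$, a contradiction.

We may thus assume $\eps_\pm=\pm1$ and $\xi_k\to\xi$. Lemma \ref{cone} with $\lambda=0$ gives $\p_eu\ge0$ in $\R^n$ whenever $e\cdot\xi>0$. Hence $u$ depends only on $x\cdot\xi$.
\end{proof}

\section{The mean curvature of $\{u=0\}$}

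From now on $\ell:=L^{1/10}$.

\begin{defn}
Let $\Omega\subset B_R'$ be open and $Re^{-2\ell}\le\sigma\le RL^{-1/2}$. A $1$-Lipschitz function $f:\R^m\to\R$ is a \emph{sheet of width $\sigma$ over $\Omega$}, with orientation $\eps=\pm1$, if in the tube
$$P=\{x'\in\Omega,\ |x_n-f(x')|<\sigma\}$$
the set $\{u=0\}$ is the graph of $f$, and $\eps\p_nu\ge c_0/2$ on $\T\cap P$.

A point $x\in\T$ is \emph{$\rho$-regular} if, after a rigid motion taking $x$ to $0$, it belongs to the tube $P$ of a sheet of width $\rho(\log\rho)^{-1/2}$ over $B_\rho'$, and
$$w\ge c_0,\qquad|\nu-e_n|\le1/10\qquad\mbox{on}\quad\T\cap P.$$
\end{defn}

A $\rho$-regular point is $\rho'$-regular for $C\le\rho'\le\rho$. An $s$-flat point is $(s/4)$-regular if $s$ is large.

Let $\Omega_\sigma=\{x'\in\Omega:\dist(x',\p\Omega)>\sigma\}$. In a tube, $\T$ lies within bounded distance of the graph. So by Lemma \ref{den} a), for $x'\in\Omega_{\sigma/4}$ and $|x_n-f|\le\sigma/2$,
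\be\label{dec}
w\le C(1+|x_n-f|)^{-3/2},\qquad1-|u|\le C(1+|x_n-f|)^{-1}.
\ee
To a sheet we associate the functions
$$u_f:=\sign(x_n-f(x')),\qquad\zeta_f:=\chi_{\sigma/4}\big((x_n-f(x'))e_n\big),$$
and the force exerted by the rest of the interface,
$$\mathcal F(x'):=\big(K*(\eps\sign u-u_f)\big)(x',f(x')).$$
Clearly $|\mathcal F|\le C/\sigma$ in $\Omega_\sigma$.

Let $a(p)=p/\sqrt{1+|p|^2}$ and $\kappa=|B_1'|$. We have $\int_{\R^m}K(h,t)\,dh=\kappa t^{-2}$. With $\mathsf g=I+p\otimes p$, a linear change of variables gives
\be\label{sph}
\int_{S^{m-1}}\theta\otimes\theta\,\big(1+(p\cdot\theta)^2\big)^{-\frac{m+2}2}d\theta=\frac{\kappa\,\mathsf g^{-1}}{\sqrt{\det\mathsf g}}=\kappa\,Da(p).
\ee

\begin{prop}[Equation of a sheet]\label{MC}
A sheet satisfies
$$\kappa L\,\dv a(\nabla f)=\mathcal F+\dv E\qquad\mbox{in}\quad\Omega_\sigma,$$
where $|E|\le CL^{1/4}+CL\one_{\Omega^*}$, for a set $\Omega^*$ with $|\Omega^*|\le e^{-L^{1/4}}R^m$.
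\end{prop}

\begin{proof}
After replacing $u$ by $-u$ and reflecting $W$, we may assume $\eps=1$. Let $\psi\in C_c^\infty(\Omega_\sigma)$ and $\varphi=\psi\zeta_f$. We write $\|\cdot\|$ for the $L^1$ norm, and recall that $\|\psi\|\le CR\|\nabla\psi\|$. For a radial kernel $k$ set
$$I_k:=\iint\varphi\,\p_nu\,(\bar u-u)\,k(x-y),\qquad I_k^f:=2\int\psi(x')\,(k*u_f)(x',f(x'))\,dx'.$$
By the equation and \eqref{dec},
$$I_K=-\int\psi\,\p_n\zeta_f\,W(u)=O(\sigma^{-2}\|\psi\|)=O(\|\nabla\psi\|).$$
Let $s=Re^{-L^{1/4}}\ll\sigma$, and split $K$ into
$$k_1=K\chi_L,\qquad k_2=K(\chi_s-\chi_L),\qquad k_3=K(1-\chi_s).$$

{\it Step 1: passing from $u$ to $u_f$.} For $k=k_1$ or $k_2$ we integrate by parts and symmetrize:
$$I_k=\frac12\iint(u-\bar u)^2\,\p_n\varphi\,k+\frac14\iint(u-\bar u)^2(\varphi-\bar\varphi)\,\p_nk.$$
The same formula with $u_f$ in place of $u$ gives $I_{k_2}^f$. For the contributing pairs with $\zeta_f\ne1$ at $x$ or at $y$, we have $u_f=\bar u_f$ and $|u-\bar u|\le C\sigma^{-3/2}|x-y|$. They contribute $O(\|\nabla\psi\|)$. For the other pairs $\p_n\varphi=0$ and $\varphi-\bar\varphi=\psi-\bar\psi$. Along vertical segments of the tube, \eqref{dec} gives
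$$\int(u(x+h)-u(x))^2dx_n\le C\min\{|h|,|h|^2\},\qquad\int|u-u_f|\,dx_n\le CL.$$
Since $\|\psi(\cdot+h')-\psi\|\le|h|\,\|\nabla\psi\|$, we obtain
$$|I_{k_1}|\le C\log L\,\|\nabla\psi\|,\qquad|I_{k_2}-I^f_{k_2}|\le C\|\nabla\psi\|.$$

Next,
$$I_{k_3}=\int\varphi\,\p_nu\,(k_3*u)+\frac{\|k_3\|}2\int\p_n\varphi\,(u^2-1).$$
The last term is $O(s^{-1}\sigma^{-1}\|\psi\|)$. The function $k_3*u$ is bounded by $C/s$ and its gradient by $C/s^2$. By \eqref{dec}, the first term equals
$$2\int\psi\,(k_3*u)(x',f(x'))\,dx'+O(\sigma^{1/2}s^{-2}\|\psi\|).$$
Since $(u-\sign u)^2\le CW(u)$, Lemma \ref{den} b) gives $|k_3*(u-\sign u)|\le Ls^{-3/2}$. All these errors are less than $\|\psi\|/R$. In conclusion, with $k=K(1-\chi_L)$,
\be\label{sharp}
I_k^f+2\int\mathcal F\psi=O(\log L\,\|\nabla\psi\|).
\ee

{\it Step 2: localization.} Let $\delta_hf=f(x'+h)-f(x')$ for $h\in\R^m$. By symmetrization,
$$I_k^f=2\iint\delta_h\psi\,\Big(\int_0^{\delta_hf}k(h,\tau)\,d\tau\Big)dh\,dx'.$$
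The inner integral vanishes for $|h|<L/4$ and is always $O(|h|^{-m-1})$. For $|h|\ge L$ it equals $|h|^{-m-1}\Theta(\delta_hf/|h|)$, where $\Theta(t)=\int_0^t(1+\tau^2)^{-(m+2)/2}d\tau$. Hence the ranges $|h|\le L$ and $|h|\ge R$ contribute $O(\|\nabla\psi\|)$, and $s\le|h|\le R$ contributes $O(L^{1/4}\|\nabla\psi\|)$.

Let $\Omega^*$ be the set of $y'\in\Omega$ for which $(y',f(y'))$ is not $4s$-flat. Corollary \ref{count} gives $|\Omega^*|\le L^CR^{m-2}s^2$, as required. For $L<|h|<s$ we write $\delta_h\psi=\int_0^1h\cdot\nabla\psi(y')\,dt$ with $y'=x'+th$. If $y'\in\supp\psi\setminus\Omega^*$ then
$$\delta_hf/|h|=\nabla f(y')\cdot h/|h|+O(1/L).$$
By \eqref{sph}, $\int_{S^{m-1}}\Theta(p\cdot\theta)\,\theta\,d\theta=\kappa a(p)$. So this range contributes
$$2\kappa\log(s/L)\int a(\nabla f)\cdot\nabla\psi+O\Big(\int(1+L\one_{\Omega^*})|\nabla\psi|\Big).$$
Since $\log(s/L)=L+O(L^{1/4})$, the conclusion follows from \eqref{sharp} by duality.
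\end{proof}

\begin{lem}[Continuity of the normal]\label{C1}
Let $0$ be $R$-regular, with tube $P$ of width $\sigma$. There is a constant $\alpha>0$ such that, for $x_1,x_2\in\T\cap P$ lying over $B'_{R/4}$,
$$|\nu(x_1)-\nu(x_2)|\le C\big(|x_1-x_2|/R\big)^\alpha+o(1).$$
Moreover, if $I$ is a segment of length $\sigma/2$ centered at $x_1$, making an angle at most $\pi/4$ with $\nu(x_1)$, then
\be\label{fib}
\int_Iw\,|\nu-\nu(x_1)|=o(1).
\ee
\end{lem}

\begin{proof}
We modify $a(p)$ for $|p|>1$ so that it is uniformly elliptic. Let $y'\in B'_{R/2}$ and $RL^{-8}\le t\le R/4$. Denote by $p(y',t)$ the average of $\nabla f$ in $B_t'(y')$, and by $\omega(y',t)^2$ the average of $|\nabla f-p(y',t)|^2$.

Let $f_0$ solve $\dv a(\nabla f_0)=0$ in $B'_t(y')$ with boundary data $f$. We test Proposition \ref{MC} with $f-f_0$. Since $t|\mathcal F|\le CL^{1/2}$, the average of $|\nabla f-\nabla f_0|^2$ is at most $C/L$. The De Giorgi--Nash estimate for $\nabla f_0$ then gives, for a fixed small $\theta$,
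$$\omega(y',\theta t)\le\theta^\alpha\omega(y',t)+CL^{-1/2}.$$
We iterate over $O(\log L)$ scales and obtain
$$\omega(y',t)+|p(y',t)-p(z',t)|\le C\Big(\frac{t+|y'-z'|}R\Big)^\alpha+o(1),\qquad y',z'\in B'_{R/2}.$$

Now take $r=R/L$ and $t=r(\log r)^{-6}$, and let $e$ be the upward normal to the plane of slope $p(x_1',t)$. Fix $\lambda\in[1/2,1)$. For each $y\in\T\cap B_r(x_1)$ we have $\nu\cdot e\ge(1+\lambda)/2$ on half of the graph over $B'_{t/2}(y')$. Since $w\ge c_0$ there and $D^2u$ is bounded, the integral in \eqref{conehyp} is at least $c(\lambda)t^m$. We apply Lemma \ref{cone} in $B_r(x_1)$ and let $\lambda\to1$. We find $\nu=e+o(1)$ on $\T\cap B_{r/4}(x_1)$, which proves the first statement.

By \eqref{res}, the subsolution $w-\nu(x_1)\cdot\nabla u=\frac12w|\nu-\nu(x_1)|^2$ is $o(1)$ at bounded distance from $x_1$. Now \eqref{fib} follows from \eqref{dec}.
\end{proof}

Thus the rescaled sheets through regular points are precompact in $C^1$. In the next lemma $u$ may be moved by a rigid motion depending on $R$.

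\begin{lem}[Limits of sheets]\label{lim}
Let $M$ be a hypersurface immersed in $\R^n$. Assume that, along a sequence $R\to\infty$, the immersion of each open $M'\Subset M$ is the $C^1$ limit of embeddings onto sets $R^{-1}M_R'$. Here $M_R'\subset\{u=0\}$ consists of $c(M')R$-regular points. Then $M$ is two-sided, minimal and stable.
\end{lem}

\begin{proof}
A limit of $\nu$ orients $M$. By Proposition \ref{MC}, $M$ is minimal, hence smooth.

Let $0\le\varphi_0\in C_c^\infty(M')$. Let $\sigma=cRL^{-1/2}$, with $c$ so small that $B_{10\sigma}(x)$ lies in the tube of $x$ for all $x\in M_R'$. In the $\sigma$-neighborhood of $M_R'$ we define $\varphi(x)=\varphi_0(\pi(x/R))\zeta(x)$. Here $\pi$ is the nearest point projection on the corresponding local piece of $M$. The function $\zeta$ is a cutoff in the distance to $M_R'$, equal to $1$ up to $\sigma/2$ and to $0$ after $\sigma$. We write \eqref{SZ} as
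$$0\le\iint\big[\nabla u\cdot\nabla\bar u\,(\varphi^2+\bar\varphi^2)-2w\bar w\varphi\bar\varphi\big]K,$$
and split $K=K\chi_\sigma+k$.

{\it The far part.} It equals $2\int\varphi w\Psi$, with
$$\Psi(x)=\varphi(x)\,\nu(x)\cdot(k*\nabla u)(x)-(k*(\varphi w))(x).$$
Integration by parts gives $\Psi\le C\sigma^{-2}$. The measure $\varphi w\,dx$ has mass $O(R^m)$. By \eqref{dec} and \eqref{fib}, up to a mass $o(R^m)$ it is carried by points $x$ within distance $L$ of $M_R'$ where $\nu(x)$ is $o(1)$-close to the normal of $M_R'$.

Along a sequence of such points we may assume that $\nu(x)\to e$ and $u(x+\sigma\,\cdot)\rightharpoonup v$. Then $|v|\le1$, and $v=\sign(y\cdot e)$ for $|y\cdot e|<1$. Let $k_0=K(1-\chi)$. Outside this slab $-\p_ek_0$ has the sign of $y\cdot e$, so
$$\sigma^2\,\nu\cdot(k*\nabla u)\to-\int v\,\p_ek_0\le2\int_{e^\perp}k_0.$$
On the other hand, the sheet near $x$ alone gives
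$$\sigma^2\,k*(\varphi w)\ge2\varphi(x)\int_{e^\perp}k_0-o(1).$$
Hence $\Psi\le o(\sigma^{-2})$ at these points, and the far part is at most $o(LR^{m-2})$.

{\it The near part.} It equals $I_1-I_2$, where
$$I_1=\iint w\bar w(\varphi-\bar\varphi)^2K\chi_\sigma,\qquad I_2=\iint\varphi^2w\bar w|\nu-\bar\nu|^2K\chi_\sigma.$$
Only one local sheet is involved. By a partition of unity we may work in coordinates in which $M$ is a graph of small slope, with metric $\mathsf g$. Let $h=y'-x'$ and $\theta=h/|h|$.

By \eqref{dec}, each dyadic range of $|x-y|$ contributes $O(R^{m-2})$ to $I_1$, and so does the range $|x-y|\le1$. The points at distance more than $L$ from the sheet contribute $o(LR^{m-2})$. So we may restrict $I_1$ to the fibers $|x_n-f(x')|\le L$, $|y_n-f(y')|\le L$, and to $L^2\le|h|\le\sigma/10$. The same restriction decreases $I_2$. In this region
$$K=(1+o(1))\,|h|^{-m-2}(\mathsf g\theta\cdot\theta)^{-\frac{m+2}2}.$$
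By \eqref{fib}, the mass of $w\,dx_n$ on a fiber tends uniformly to $2\sqrt{\det\mathsf g}$. Now \eqref{sph} gives
$$L^{-1}R^{2-m}I_1\to4\kappa\int_M|\nabla\varphi_0|^2.$$

For $I_2$ we argue as in \cite{BBM}. By Jensen's inequality we may replace $\nu$ by its average on the fiber with respect to $w\,dx_n$. After rescaling by $R$, these averages converge uniformly to the normal $\nu_M$. Fix $\theta$ and $\tau\in(0,1)$, and let $|h|=R^\tau$. The corresponding difference quotients converge to $\p_\theta\nu_M$ as distributions, so their weighted $L^2$ norms are lower semicontinuous. Fatou's lemma in $(\tau,\theta)$ and \eqref{sph} give
$$\liminf L^{-1}R^{2-m}I_2\ge4\kappa\int_M|\nabla\nu_M|^2\varphi_0^2.$$
This proves the stability inequality for $M$.
\end{proof}

\section{Separation of sheets}

For $r_1>0$ and $0<\gamma\le1/4$ we define
$$g(d):=\min\big\{(d/r_1)^\gamma,\ (d/r_1)^{-9/4}\big\}.$$
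For $B>0$ and $\xi_0\in[0,1]$ we have
\be\label{young}
Bg^2\xi_0^6\le\tfrac12\,(r_1/d)^2g^2\xi_0^8+CB^{13/4}.
\ee
Indeed, if the first term on the right is smaller than the left side, then $\xi_0^2\le2B(d/r_1)^2$. We then use $\xi_0^6\le\xi_0^{9/2}$ and $g^2(d/r_1)^{9/2}\le1$.

\begin{prop}[Gap inequality]\label{gap}
Consider a sequence $R\to\infty$, and numbers $\omega\to\infty$. Let $f_1<f_2$ be sheets of width $\sigma$ over $\Omega$, with no zeros of $u$ between them, and let $d=f_2-f_1$. Let $\xi$ have compact support in $\Omega_\sigma$, with $0\le\xi\le1$ and $|\nabla\xi|\le C/\sigma$. For each $x'\in\supp\xi$ assume that the cylinder
$$\mathcal C(x')=\{|y'-x'|<\omega d(x'),\ |y_n-f_1(x')|<\omega d(x')\}$$
lies over $\Omega$, and that all points of $\T\cap\mathcal C(x')$ are $\sigma L^{1/2}$-regular, with $\nu=\pm e_n+o(1)$ uniformly. Then, with $g=g(d)$,
$$\int\frac{g^2\xi^2}{d^2}\le C\gamma^{-2}L\int g^2|\nabla\xi|^2+o(1)\int g^2\xi^2\mathcal E+e^{-\ell}R^{m-2},$$
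uniformly in $r_1$ and $\gamma$. Here
$$\mathcal E(x'):=\sum_{j=1,2}\ \sum_{i\ne j}(t_i-t_j)^{-2},$$
and $\cdots<t_0<t_1=f_1(x')<t_2=f_2(x')<t_3<\cdots$ are the heights of the zeros of $u$ on the axis of $\mathcal C(x')$.
\end{prop}

\begin{proof}
In the inner half of $\mathcal C(x')$ the zero set consists of graphs of slope $o(1)$ through the points $(x',t_i)$. They are at least $\sigma/2$ apart, and their orientations $\eps_i$ alternate.

{\it Step 1: stability.} Let $\psi=g(d)\xi$, so $|\psi|\le1$ and $|\nabla\psi|\le C/\sigma$. We claim that
\be\label{st}
4\int\frac{\psi^2}{d^2}\le(1+o(1))L\int|\nabla\psi|^2+o(1)\int\psi^2\mathcal E+O(R^{m-2-c}).
\ee
Let $v=\p_nu$ and $\varphi=\psi(\zeta_{f_2}-\zeta_{f_1})$. By \eqref{gs},
$$\iint v\bar v(\varphi-\bar\varphi)^2K\ge0.$$
We write $v=v_0+v_1+v_2$, with $v_j=v\zeta_{f_j}\one_{\Omega_{\sigma/4}}$ for $j=1,2$. Recall that $R/\sigma=R^{o(1)}$. By Lemma \ref{den} a), each of the following operations produces an error $O(R^{m-2-c})$: changing the integrand by discarding the points where $0<\zeta_{f_j}<1$, and, in the interaction between different graphs, replacing $v\,dx$ near the $i$th graph by the measure $2\eps_i\,dx'$ on it.

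The interaction of $v_j$ with itself, $j=1,2$, is at most $\iint|v_j||\bar v_j|(\psi-\bar\psi)^2K$. By \eqref{fib}, $\int|v_j|\,dx_n=2+o(1)$ within distance $\sigma$ of $\supp\xi$, and this integral is bounded everywhere. We use $\int(\delta_h\psi)^2\le\int(h\cdot\nabla\psi)^2$ and $K\le|h|^{-m-2}$, where $h=y'-x'$. The range $1\le|h|\le\sigma$ gives at most $(4\kappa+o(1))L\int|\nabla\psi|^2$. The remaining ranges give $O(\ell)\int|\nabla\psi|^2$.

Next let $x=(x',t_j)$, with $j\in\{1,2\}$ and $x'\in\supp\xi$. We have
\begin{align*}
(K*v_{3-j})(x)&=2\kappa\eps_{3-j}\,d^{-2}+o(\mathcal E),\\
(K*v_0)(x)&=2\kappa\sum_{i\ne1,2}\eps_i(t_i-t_j)^{-2}+o(\mathcal E).
\end{align*}
To see this, let $\tau=\omega d(x')/4$. The kernel $K(1-\chi_\tau)$ contributes $O(\tau^{-2})=o(d^{-2})$. This follows by integration by parts for $v$, and from the bounded mass of the fibers for $v_1$ and $v_2$. For the kernel $K\chi_\tau$, replacing the $i$th graph by the plane $\{y_n=t_i\}$ costs $o(1)(t_i-t_j)^{-2}$. Finally, the function
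$$t\mapsto\kappa t^{-2}-\int(K\chi_\tau)(h,t)\,dh$$
has supremum and total variation $O(\tau^{-2})$, so its alternating sums are $O(\tau^{-2})$.

We write $(\psi+\bar\psi)^2=2\psi^2+2\bar\psi^2-(\psi-\bar\psi)^2$. The interaction between $v_1$ and $v_2$ is then
$$2\iint v_1\bar v_2(\psi+\bar\psi)^2K=-32\kappa\int\frac{\psi^2}{d^2}+o(1)\int\psi^2\mathcal E+O(\ell)\int|\nabla\psi|^2.$$
Up to $o(1)\int\psi^2\mathcal E$, the interaction with $v_0$ is
$$8\kappa\int\psi^2\sum_{i\ne1,2}\eps_2\eps_i\big[(t_i-t_2)^{-2}-(t_i-t_1)^{-2}\big].$$
The sums over $i\ge3$ and over $i\le0$ are alternating, their terms decrease in size, and they start with a negative term. So they are nonpositive, and \eqref{st} is proved.

{\it Step 2: the equation.} In $\mathcal C(x')$ we have
$$\eps_1\sign u-u_{f_1}\ge-2\cdot\one_{\{y_n\ge f_2\}},\qquad\eps_2\sign u-u_{f_2}\le2\cdot\one_{\{y_n\le f_1\}}.$$
Therefore $\mathcal F_2-\mathcal F_1\le(4\kappa+o(1))/d$ on $\supp\xi$. There we also have
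$$a(\nabla f_2)-a(\nabla f_1)=\nabla d+o(|\nabla d|).$$
Let $G(d)=\int_d^\infty g'^2$. A direct computation gives
$$G\le\frac{81}{88}\,\frac{g^2}d,\qquad\gamma\,\frac gd\le|g'|\le\frac94\,\frac gd.$$
Let $E$ be the difference of the two error fields in Proposition \ref{MC}, and denote
$$I=\int\frac{g^2\xi^2}{d^2},\quad I'=\frac1L\int|E|^2\frac{g^2\xi^2}{d^2},\quad D=L\int g'^2|\nabla d|^2\xi^2,\quad Y=L\int g^2|\nabla\xi|^2.$$
Since $d\ge\sigma$, we have $I'\le CL^{-1/2}I+o(e^{-\ell}R^{m-2})$. We subtract the equations of the two sheets and test with $G(d)\xi^2$:
$$(1-o(1))D\le\frac{81}{88}(4+o(1))I+C\gamma^{-1}\sqrt{DY}+C\sqrt{I'}\,(\sqrt D+\sqrt Y).$$
Hence $D\le3.7\,I+C\gamma^{-2}Y+o(e^{-\ell}R^{m-2})$. Since $L\int|\nabla\psi|^2\le(\sqrt D+\sqrt Y)^2$, the conclusion follows from \eqref{st}.
\end{proof}

\emph{From now on we assume $n\le7$}, that is $m\le6$.

\begin{prop}[Improvement of regularity]\label{dbl}
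There is a large $\rho_0$ with the following property. If $\rho\ge\rho_0$, $x\in\T$, and all points of $\T\cap B_{\rho_0\rho}(x)$ are $\rho$-regular, then $x$ is $2\rho$-regular.
\end{prop}

\begin{proof}
Assume that this fails along a sequence $\rho_0\to\infty$, and place $x$ at the origin. Take any bounded sequence of points of $\rho^{-1}\{u=0\}$. By Lemma \ref{C1}, the components through them subconverge, as pointed immersions in $C^1$, to a complete hypersurface. By Lemma \ref{lim} and (M1) it is a hyperplane. Two such hyperplanes cannot be transversal, since the zero set is embedded at regular points. Hence, after passing to a subsequence and rotating,
$$\nu=\pm e_n+o(1)\quad\mbox{on}\quad\T\cap B_{2N\rho},\qquad\mbox{for each fixed }N.$$

Let $R=N\rho$ and $\sigma=\frac12\rho L^{-1/2}$. The zero set near $0$ continues to a sheet of width $\sigma$ and slope $o(1)$ over $B_R'$. Since $0$ is not $2\rho$-regular, $u$ has another zero within vertical distance $6\sigma$ of this sheet, over $B'_{2\rho}$. So there are two consecutive sheets over $B_R'$ whose gap satisfies
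$$\sigma\le d\le o(\rho),\qquad\inf_{B'_{2\rho}}d\le6\sigma.$$

By Proposition \ref{MC}, the function $d(\rho\,\cdot)/\sigma$ solves in $B_8'$ a uniformly elliptic equation in divergence form. Its right side is the sum of a bounded function and the divergence of a field which tends to $0$ in every $L^p$, $p<\infty$. The Harnack inequality \cite[Theorems 8.17, 8.18]{GT} gives $d\le C\sigma$ in $B'_{2\rho}$, with $C$ independent of $N$.

We apply Proposition \ref{gap} with $r_1=\sigma$, $\gamma=1/4$ and $\xi=\xi_0^4$, where $\xi_0=\chi_{R/2}(x',0)$. Here $\mathcal E\le C\sigma^{-2}$. We multiply by $\sigma^2$ and use \eqref{young} with $B=CN^{-2}$:
$$c\rho^m\le\int(\sigma/d)^{13/2}\xi_0^8\le CN^{m-13/2}\rho^m+o(\rho^m).$$
Since $m\le6$, this is a contradiction for $N$ large.
\end{proof}

We define the irregular set
$$Z:=\{x\in\T:\ x\mbox{ is not $\rho_0$-regular}\}.$$
By induction, points of $\T$ at distance at least $2^j\rho_0^2$ from $Z$ are $2^j\rho_0$-regular. Thus
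\be\label{reg}
x\in\T,\quad\dist(x,Z)\ge r\ge C\qquad\Longrightarrow\qquad x\mbox{ is $cr$-regular}.
\ee
Points of $Z$ are not $s$-flat for any large $s$, so Corollary \ref{count} a) applies to $Z$.

\section{Blow-down limits}

In this section we assume $Z\ne\emptyset$, and show that $\T$ is flat around $Z$ on a long range of scales. We set $r_*:=Re^{-\ell}$.

\begin{prop}\label{window}
There is a sequence $R\to\infty$, and numbers $\eta\to0$, such that after a rigid motion depending on $R$ we have $0\in Z$ and
\be\label{slab}
|x_n-z_n|\le\eta\max\{|x-z|,r_*\}\qquad\mbox{for all}\quad x\in\T\cap B_{20R},\quad z\in Z\cap B_{20R}.
\ee
\end{prop}

\begin{proof}
{\it Step 1: choice of scales.} The function $\Phi_*(r)=\inf_{z\in Z}\Phi(z,r)$ is nondecreasing, and $0\le\Phi_*(r)\le C(\log r)^{3/2}$. By the pigeonhole principle in the variable $\log r$, there are arbitrarily large $R$ with
$$\Phi_*(Re^{2\ell})-\Phi_*(Re^{-2\ell})\le C\ell L^{1/2}.$$
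We place the origin at a point of $Z$ with $\Phi(0,Re^{2\ell})\le\Phi_*(Re^{2\ell})+1$. For $z\in Z\cap B_{Re^\ell}$,
$$\Phi(z,Re^\ell)\le\Phi(z,Re^{2\ell}-|z|)\le(1-e^{-\ell})^{-m}\Phi(0,Re^{2\ell})\le\Phi_*(Re^{2\ell})+2.$$
Then \eqref{mon} gives, for all such $z$,
\be\label{drop}
\int_{Re^{-2\ell}<|X-z|<Re^\ell}\frac{((X-z)\cdot\nabla U)^2}{|X-z|^{m+2}}\,dX\le C\ell L^{1/2}=o(L).
\ee

Choose centers $z\in Z$ with $|z|=O(R)$, and radii $r$ with $cr_*\le r\le CR$. Along a subsequence, in the local Hausdorff sense,
$$(\T-z)/r\to\Lambda,\qquad(Z-z)/r\to S,\qquad0\in S\subset\Lambda.$$
We call $(\Lambda,S)$ a \emph{blow-down}, and denote by $V$ the linear span of $S$.

{\it Step 2: two blow-downs with the same centers have the same set $\Lambda$.} Let $\phi\in C_c^\infty(\R^{n+1}\setminus\{0\})$, and
$$M(r)=r^{-m}\int\phi^2\Big(\frac{X-z}r\Big)d\mu.$$
By \eqref{poh}, Lemma \ref{den} b) and the Cauchy--Schwarz inequality,
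$$|rM'|\le CL^{1/2}+M^{1/2}q(r),$$
where $\int q^2\,dr/r\le C\ell L^{1/2}$ by \eqref{drop}. Hence $(M+L^{1/2})^{1/2}$ oscillates by at most $C\ell L^{1/4}=o(L^{1/2})$ over our range of radii.

Suppose that $p$ belongs to the limit for the radii $r$, but not to the one for the radii $\tilde r$. Take $\phi$ supported near $p$, with $\phi(p)=1$. Then $M(r)\ge cL$ by Corollary \ref{count} b), while $M(\tilde r)=O(1)$ by Lemmas \ref{Dir} and \ref{den} a). This is a contradiction.

In particular $\Lambda$ is a cone. By changing the centers, it is a cone with respect to each point of $S$. Therefore $\Lambda+V=\Lambda$.

{\it Step 3: the leaves.} By \eqref{reg} and Lemmas \ref{C1} and \ref{lim}, through each $p\in\Lambda\setminus S$ there passes a minimal graph of small slope and of size $c\dist(p,S)$, contained in $\Lambda$. These graphs do not cross. By the strong maximum principle they form a minimal lamination of $\R^n\setminus S$.

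We claim that the leaf through $p$ is tangent to $p-p_0$ for every $p_0\in S$. After changing centers we may take $p_0=0$. If the claim fails, then $|\nu(x)\cdot(x-z)|\ge cr$ on a piece of sheet of size $cr$ near $z+rp$. For $x$ on this piece and $r^{1/4}\le t\le r^{1/2}$, the function $u(x+t\,\cdot)$ is $o(1)$-close in $L^1_{loc}$ to $\sign(\nu(x)\cdot y)$. So its extension is close to $\frac2\pi\arctan(\nu(x)\cdot y/y_{n+1})$, in $C^1_{loc}$ of the open half space. It follows that
$$|(X-z)\cdot\nabla U|\ge cr/t$$
at the points $X=(y,t)$ with $y$ within distance $t$ of the piece. These points contribute at least $c\int_{r^{1/4}}^{r^{1/2}}dt/t\ge cL$ to \eqref{drop}, a contradiction.

{\it Step 4: either $\Lambda$ lies in a hyperplane, or $S$ contains a subspace of dimension $m-1$.} By Step 3 the leaves are tangent to $V$ and to the radial direction. Let $k=n-\dim V$.

If $k=0$ there are no leaves, and $S=\Lambda=\R^n$. If $k=1$ no leaf contains a point outside $V$, so $\Lambda=V$.

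If $k=2$, then $\Lambda\setminus V$ is a union of half hyperplanes bounded by $V$, each contained in a leaf. Suppose there is $p\in V\setminus S$. The local graphs have uniform size near $p$, so each of these half hyperplanes continues analytically through $p$. Since the graphs do not cross, $\Lambda$ lies in one hyperplane. If there is no such $p$ then $S=V$.

If $k\ge3$ and $\Lambda\ne V$, then $\Lambda\setminus V$ is the product of $V$ with the cone over a minimal lamination $\Gamma$ of $S^{k-1}$. For $k=3$, $\Gamma$ is a single great circle. For $4\le k\le7$ it has no limit leaves by (M2). So it is a closed embedded hypersurface, two-sided, and connected by Frankel's theorem. Near a compact part of $\Lambda\setminus V$ the rescaled zero set is a finite covering of it. The sheets of this covering are ordered, hence they are graphs. By Lemma \ref{lim}, $\Lambda\setminus V$ is stable, and so is the cone over $\Gamma$. By (M3), $\Lambda$ is a hyperplane.

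{\it Step 5: conclusion.} We fix a subsequence for which the blow-down $(\Lambda_0,S_0)$ with $z=0$ and $r=R$ exists. Since $\Lambda_0$ is invariant under translations by $S_0$, Step 2 shows that $\Lambda=\Lambda_0$ for \emph{every} blow-down along this subsequence. If $\Lambda_0$ lies in a hyperplane, \eqref{slab} follows after a rotation.

Otherwise, by Step 4, every $S$ contains a subspace of dimension $m-1$. Fix $\theta$ small. For all large $R$, all $z\in Z\cap B_R$ and all $r\in[r_*,R]$, the set $Z\cap B_{r/2}(z)$ then contains at least $\theta^{3/2-m}$ points which are $4\theta r$-separated. We iterate this, starting from $z=0$ and $r=R$. We find $c(R/r_*)^{m-3/2}$ points of $Z\cap B_R$ which are $r_*$-separated. Corollary \ref{count} a) gives $ce^{\ell/2}\le L^C$, which is false for large $R$.
\end{proof}

\section{Proof of the main theorems}

\begin{prop}\label{empty}
The set $Z$ is empty.
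\end{prop}

\begin{proof}
Assume not, and take the sequence given by Proposition \ref{window}.

{\it Step 1: decomposition into graphs.} For $x'\in B_R'$ let $\delta(x')\le|x'|$ be the distance from $x'$ to the projection of $Z\cap B_{10R}$. Let $x\in\T$, with $x'\in B_R'$, $|x_n|<10R$ and $\delta=\delta(x')>r_*$. By \eqref{slab} we have $|x_n|\le2\eta R$, and by \eqref{reg} the point $x$ is $c\delta$-regular. Again by \eqref{slab}, its sheet lies in a horizontal slab of height $C\eta\delta$. So Lemma \ref{C1} gives
$$\nu(x)=\pm e_n+o(1).$$
Hence, over each component of $\{\delta>r_*\}$, the zero set in $\{|x_n|<10R\}$ consists of finitely many graphs $f_1<\dots<f_N$ of slope $o(1)$. Their gaps $d_i=f_{i+1}-f_i$ satisfy
\be\label{gaps}
cL^{-1/2}\delta\le d_i\le C\eta\delta,\qquad\mbox{and so}\quad N\le L^{1/2}.
\ee

Let $\{z_j\}$ be a maximal $r_*$-separated subset of $Z\cap B_{10R}$. It has at most $L^C(R/r_*)^{m-2}$ elements. The union $H$ of the closed balls $\overline{B'}_{10r_*}(z_j')$ has perimeter at most $L^CR^{m-2}r_*$. By the relative isoperimetric inequality, one component $\Omega$ of $B_R'\setminus H$ satisfies
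\be\label{giant}
|B_R'\setminus\Omega|\le L^Ce^{-\ell}R^m.
\ee

We now consider the graphs over $\Omega$. For $x',y'\in\Omega$ we have
$$|f_i(x')-f_i(y')|\le o(1)|x'-y'|.$$
This follows from the slope bound if $|x'-y'|\le\delta(x')/2$, and from \eqref{slab} otherwise. After a Lipschitz extension, the $f_i$ are sheets of width $\sigma=cr_*L^{-1/2}$ over $\Omega$.

{\it Step 2: $N\ge2$.} By Corollary \ref{count} b), the projection of $\{u=0\}\cap B_R$ contains a ball of radius $RL^{-C}$. This ball meets $\Omega$ by \eqref{giant}, so $N\ge1$.

Suppose $N=1$, say with $\nu=e_n+o(1)$ on the sheet. Let $r=R/2$, $t=r(\log r)^{-6}$ and $x\in\T\cap B_r$. We claim that $|f_1-x_n|=o(t)$ on $\Omega\cap B'_{t/2}(x')$. If $\delta(x')\le t$ this follows from \eqref{slab}. If $\delta(x')>t$, then $B'_{t/2}(x')$ misses $H$ and meets $\Omega$. So it lies in $\Omega$, and $x$ is within bounded distance of the sheet.

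By \eqref{giant}, $B_t(x)$ therefore contains a part of the sheet of area $ct^m$. So Lemma \ref{cone} applies in $B_r$, with $e=e_n$ and $\lambda=1-10^{-3}$. It gives $w\ge c_0$ and $|\nu-e_n|\le1/10$ on $\T\cap B_{R/8}$. Then $0$ is $\rho_0$-regular, which contradicts $0\in Z$.

{\it Step 3: $N\ge2$ is impossible.} We choose
$$r_1=RL^{-20},\qquad\gamma=1/\log L,\qquad\xi=\xi_0^4\,\xi_1\one_\Omega,$$
where
$$\xi_0=\chi_{R/2}(x',0),\qquad\xi_1=\min\Big\{1,\Big(r_*^{-1}\min_j|x'-z_j'|-20\Big)^+\Big\}.$$
On $\supp\xi$ we have $\dist(x',\p\Omega)\ge\delta(x')/2$. By \eqref{gaps}, Proposition \ref{gap} applies to each pair $f_i,f_{i+1}$, with $\omega=\eta^{-1/2}$. We add these inequalities, and set
$$I:=\sum_i\int\frac{g(d_i)^2\xi^2}{d_i^2}.$$

First we absorb the terms $\mathcal E_i$. By convexity, $(f_{j+k}-f_j)^{-2}\le k^{-3}\sum_{l=j}^{j+k-1}d_l^{-2}$. Hence
$$\mathcal E_i\le C\sum_l(1+|i-l|)^{-2}d_l^{-2}.$$
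If $d_l\le d_i$, then \eqref{gaps} gives $g(d_i)\le(d_i/d_l)^\gamma g(d_l)\le L^\gamma g(d_l)$, and $L^\gamma\le3$ by our choice of $\gamma$. So in all cases
$$g(d_i)^2d_l^{-2}\le g(d_i)^2d_i^{-2}+9\,g(d_l)^2d_l^{-2}.$$
It follows that $\sum_i\int g(d_i)^2\xi^2\mathcal E_i\le CI$, and we obtain
\be\label{fin}
I\le C\gamma^{-2}L\sum_i\int g(d_i)^2\big(R^{-2}\xi_0^6\xi_1^2+|\nabla\xi_1|^2\big)\one_\Omega+o(r_1^{m-2}).
\ee

Where $\nabla\xi_1\ne0$ we have $d_i\le r_*$. So the terms with $\nabla\xi_1$ add up to at most
$$L^CR^{m-2}(r_*/r_1)^{2\gamma}\le L^Ce^{-2\ell/\log L}R^{m-2}=o(r_1^{m-2}).$$
For the other terms we use \eqref{young} with $B=C\gamma^{-2}L(r_1/R)^2\le L^{-38}$. They add up to at most
$$\frac I2+CNr_1^{-2}R^mB^{13/4}\le\frac I2+CL^{20m-123}\,r_1^{m-2}.$$
Since $m\le6$, \eqref{fin} gives $I=o(r_1^{m-2})$.

On the other hand, by \eqref{giant} and the bound on the number of points $z_j$, we have $\xi=1$ on at least half of $B'_{r_1}$. There $d_1\le r_1$ by \eqref{gaps}, so $g(d_1)^2d_1^{-2}\ge r_1^{-2}$. Thus $I\ge cr_1^{m-2}$, a contradiction.
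\end{proof}

\begin{proof}[Proof of Theorem \ref{TM}]
If $\T=\emptyset$ then $w\equiv0$ by \eqref{res}, and $u\equiv\pm1$. Otherwise, by Propositions \ref{empty} and \ref{dbl}, each point of $\T$ is $\rho$-regular for all large $\rho$. We let $\rho\to\infty$ in Lemma \ref{C1}, and find that $\nu$ equals a constant vector $e$ on $\T$. Then \eqref{res}, applied to $w-\p_eu$, shows that $\nabla u=we$ in $\R^n$. So $u$ is a nondecreasing function of $x\cdot e$. Its limits are $\pm1$ by Lemma \ref{den} a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T8}]
Identity \eqref{gs} with $v=\p_nu>0$ shows that $u$ is stable, so only the case $n=8$ remains. We use a standard reduction, compare \cite{CC1,DSV}.

The limits $u^\pm(x')$ of $u$ as $x_n\to\pm\infty$ are stable solutions in $\R^7$, for a multiple of $W$. By Theorem \ref{TM}, each of them is a constant $\pm1$ or a layer. In particular they are global minimizers, see \cite{CS}. If both are constant then $u^\pm=\pm1$, and \cite[Theorem 1.3]{S2} applies. Otherwise one of them is a layer. Since $u^-<u<u^+$, the nonempty set $\{u=0\}$ then lies in a half space.

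We check that $u$ is a global minimizer. Let $v$ minimize the energy in a ball, with exterior data $u$. Since $u^\pm$ are minimizers, truncation at $u^\pm$ does not increase the energy, and we may assume $u^-\le v\le u^+$. These inequalities are strict by the strong maximum principle. Sliding the solutions $u(x+te_n)$ from $t=\pm\infty$ to $t=0$ gives $v=u$.

By \cite{SV1,SV2}, along a sequence $l_k\to\infty$ the sets $l_k^{-1}\{u=0\}$ converge locally uniformly to the boundary of a set of minimal perimeter. This boundary contains $0$ and lies in a half space, so it is a hyperplane. Thus \eqref{flat} holds, and $u$ is one-dimensional by \cite[Theorem 1.1]{S2}.
\end{proof}

\begin{thebibliography}{CFFFS}

\bibitem[BBM]{BBM} Bourgain J., Brezis H., Mironescu P., Another look at Sobolev spaces. {\it Optimal control and partial differential equations}, IOS, Amsterdam, 2001, 439--455.

\bibitem[CC1]{CC1} Cabr\'e X., Cinti E., Energy estimates and 1-D symmetry for nonlinear equations involving the half-Laplacian. {\it Discrete Contin. Dyn. Syst.} 28 (2010), 1179--1206.

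\bibitem[CC2]{CC2} Cabr\'e X., Cinti E., Sharp energy estimates for nonlinear fractional diffusion equations. {\it Calc. Var. Partial Differential Equations} 49 (2014), 233--269.

\bibitem[CCS]{CCS} Cabr\'e X., Cinti E., Serra J., Stable solutions to the fractional Allen-Cahn equation in the nonlocal perimeter regime. arXiv:2111.06285.

\bibitem[CS]{CS} Cabr\'e X., Sol\`a-Morales J., Layer solutions in a half-space for boundary reactions. {\it Comm. Pure Appl. Math.} 58 (2005), 1678--1732.

\bibitem[CMR]{CMR} Catino G., Mastrolia P., Roncoroni A., Two rigidity results for stable minimal hypersurfaces. {\it Geom. Funct. Anal.} 34 (2024), 1--18.

\bibitem[CDSV]{CDSV} Chan H., Dipierro S., Serra J., Valdinoci E., Nonlocal approximation of minimal surfaces: optimal estimates from stability. arXiv:2308.06328.

\bibitem[CFFFS]{CFFFS} Chan H., Fern\'andez-Real X., Figalli A., Florit-Simon E., Serra J., Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional. {\it Preprint} arXiv:2609.30194.

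\bibitem[CL]{CL} Chodosh O., Li C., Stable minimal hypersurfaces in $\R^4$. {\it Acta Math.} 233 (2024), 1--31.

\bibitem[CLMS]{CLMS} Chodosh O., Li C., Minter P., Stryker D., Stable minimal hypersurfaces in $\R^5$. arXiv:2401.01492.

\bibitem[CSV]{CSV} Cinti E., Serra J., Valdinoci E., Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces. {\it J. Differential Geom.} 112 (2019), 447--504.

\bibitem[DDW]{DDW} D\'avila J., del Pino M., Wei J., Nonlocal $s$-minimal surfaces and Lawson cones. {\it J. Differential Geom.} 109 (2018), 111--175.

\bibitem[DSTV]{DSTV} Dipierro S., Serra J., Tsiamis R., Valdinoci E., Stable $s$-minimal hypersurfaces in dimensions seven and eight. {\it Preprint} arXiv:2611.17249.

\bibitem[DSV]{DSV} Dipierro S., Serra J., Valdinoci E., Improvement of flatness for nonlocal phase transitions. {\it Amer. J. Math.} 142 (2020), 1083--1160.

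\bibitem[FeS]{FeS} Felipe-Navarro J.-C., Sanz-Perela T., Uniqueness and stability of the saddle-shaped solution to the fractional Allen-Cahn equation. arXiv:1810.08483.

\bibitem[FS]{FS} Figalli A., Serra J., On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$. {\it Invent. Math.} 219 (2020), 153--177.

\bibitem[FlS]{FlS} Florit-Simon E., Serra J., On stable solutions to the Allen-Cahn equation with bounded energy density in $\R^4$. {\it Preprint}.

\bibitem[GT]{GT} Gilbarg D., Trudinger N., {\it Elliptic partial differential equations of second order.} Springer, Berlin, 2001.

\bibitem[HLW]{HLW} Hong H., Li H., Wang G., The stable Bernstein theorem in $\R^7$. {\it Preprint} arXiv:2609.15720.

\bibitem[L]{L} Liu Y., Luo T., Wang K., Wei J., Wei Y., Wu K., Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$. {\it Preprint} arXiv:2609.21680.

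\bibitem[Ma]{Ma} Mazet L., Stable minimal hypersurfaces in $\R^6$. arXiv:2405.14676.

\bibitem[Me]{Me} Meadows A., Stable and singular solutions of the equation $\Delta u=1/u$. {\it Indiana Univ. Math. J.} 53 (2004), 1681--1703.

\bibitem[MPR]{MPR} Meeks W., P\'erez J., Ros A., Limit leaves of an $H$ lamination are stable. {\it J. Differential Geom.} 84 (2010), 179--189.

\bibitem[O]{O} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight. {\it Preprint} (2026), github.com/openai/math.

\bibitem[S1]{S1} Savin O., Rigidity of minimizers in nonlocal phase transitions. {\it Anal. PDE} 11 (2018), 1881--1900.

\bibitem[S2]{S2} Savin O., Rigidity of minimizers in nonlocal phase transitions II. {\it Anal. Theory Appl.} 35 (2019), 1--27.

\bibitem[SV1]{SV1} Savin O., Valdinoci E., $\Gamma$-convergence for nonlocal phase transitions. {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012), 479--500.

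\bibitem[SV2]{SV2} Savin O., Valdinoci E., Density estimates for a variational model driven by the Gagliardo norm. {\it J. Math. Pures Appl.} 101 (2014), 1--26.

\bibitem[Si]{Si} Simons J., Minimal varieties in Riemannian manifolds. {\it Ann. of Math.} (2) 88 (1968), 62--105.

\bibitem[SZ]{SZ} Sternberg P., Zumbrun K., Connectivity of phase boundaries in strictly convex domains. {\it Arch. Rational Mech. Anal.} 141 (1998), 375--400.

\bibitem[WW]{WW} Wang K., Wei J., Second order estimate on transition layers. {\it Adv. Math.} 358 (2019), 106856.

\end{thebibliography}
\end{document}
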